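\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}

\title{The $\ell$-modular Borcherds lift: Weil bundle, converse theorem and Picard group of the moduli of K3 surfaces}
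\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\geq 1$ and let $\mathcal K_{2d}$ be the moduli stack of primitively quasi-polarized complex K3 surfaces of degree $2d$. We prove that $\Pic(\mathcal K_{2d})$ is generated over $\Z$ by the Hodge class and the Noether--Lefschetz divisors, and we give a finite presentation of this group. Generators were known only in degree at most $8$. The proof takes the input of the Borcherds lift with coefficients in a field of characteristic $\ell$. We show that if the divisor of an orthogonal modular form is congruent modulo $\ell$ to a Heegner divisor, then this Heegner divisor is the polar part of a Jacobi form over $\F_\ell$. We then show that, for the K3 lattices, these Jacobi forms lift to $\Z$ for every prime $\ell$.
\end{abstract}

\section*{Introduction}

A K3 surface whose Picard number is larger than one lies on a Noether--Lefschetz divisor of the moduli space. Maulik and Pandharipande \cite{MP} conjectured that these divisors span the rational Picard group, and Bergeron, Li, Millson and M\oe glin \cite{BLMM} proved it by means of the theta correspondence. Their proof uses complex coefficients. It therefore gives no information on the index of the subgroup that these divisors generate. To decide whether a prime $\ell$ divides this index, one needs a theta correspondence modulo $\ell$.

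Trias \cite{Tri} developed such a theory over local fields. Starting from a modular Stone--von Neumann theorem, he builds the Weil representation directly over a coefficient field of characteristic $\ell$. He then compares theta lifts in characteristics $0$ and $\ell$ by reducing an integral model, when $\ell$ is banal. This suggests also working modulo $\ell$ with a global lift, here the multiplicative lift of Borcherds. Our Weil representation has to make sense even when $\ell$ divides the level, so we use its geometric model.

\subsection{The Picard group of the moduli of K3 surfaces}

Let $\lambda$ be the Hodge line bundle on $\mathcal K_{2d}$. For integers $n,r$ with $0\leq r\leq d$ and $r^2>4dn$, let $Z(n,r)$ be the divisor of pairs $(X,H)$ carrying an algebraic class $\beta$ such that:
$$\beta^2=2n\quad\text{and}\quad \beta\cdot H=r.$$
Each $\beta$ contributes one local branch. When $r\in\{0,d\}$, the classes $\beta$ and $\frac rdH-\beta$ define the same branch, and it is counted once. Thus $Z(-1,0)$ is the nodal divisor.

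\paragraph{Earlier contributions.} Bruinier \cite{Bru02} computed the rank of the span of these divisors. The rational conjecture was checked in low degree by geometric methods, see \cite{GLT}, and proved in general in \cite{BLMM}. Finite generation questions for Noether--Lefschetz divisors are studied in \cite{BHK}. Over $\Z$, Di Lorenzo \cite{DL} found generators in degree at most $8$. Di Lorenzo, Fringuelli and Vistoli \cite{DFV} then proved that $\Pic(\mathcal K_{2d})$ is finitely generated with torsion subgroup $\Z/2\Z$. They also proved that $\Pic(\mathcal M_{2d})$ is free, where $\mathcal M_{2d}$ is the stack of polarized K3 surfaces with at most rational double points. They point out that finding generators is an open problem beyond degree $8$. We solve it in every degree.

\begin{theorem}\label{main}
Let $d\geq1$ and $I_d=\{(n,r)\in\Z^2 \mid 1\leq r\leq d,\ 0\leq 4dn<r^2\}$.
\begin{enumerate}[label=\textup{\alph*)}]
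\item The group $\Pic(\mathcal K_{2d})$ is generated by $\lambda$, $Z(-1,0)$ and the $Z(n,r)$ with $(n,r)\in I_d$.
\item The classes $\lambda$ and $Z(n,r)$, $(n,r)\in I_d$, generate a complement to the torsion subgroup. The relations between them are exactly:
$$\frac{c(0,0)}{2}\,\lambda=\sum_{(n,r)\in I_d}c(n,r)\,Z(n,r),$$
where $\sum_{n\geq0,\,r}c(n,r)q^n\zeta^r$ runs over the weak Jacobi forms of weight $-8$ and index $d$ with integer coefficients.
\item The group $\Pic(\mathcal M_{2d})$ is generated by $\lambda$ and the irreducible Noether--Lefschetz divisors.
\end{enumerate}
\end{theorem}

\begin{rem}
There is no relation in b) when $d\leq3$. When $d=4$ the relations are the multiples of:
$$35\lambda=Z(0,4)-8Z(0,3)+28Z(0,2)-56Z(0,1).$$
The class $\lambda$ cannot be omitted in general. For $d=1$, the generic involution acts by $-1$ on $\lambda$ and trivially on the line bundle of any divisor.
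\end{rem}

\subsection{The Borcherds lift modulo $\ell$}

Let $U$ be the hyperbolic plane, $K$ an even positive definite lattice containing $E_8$, and $L=U\oplus U\oplus K$. The case of K3 surfaces is $K=E_8^2\oplus\langle 2d\rangle$. The Borcherds lift sends an integral Jacobi form of weight $0$ and index $K$ to a meromorphic modular form for $L$. Its divisor is the Heegner divisor $Z(a)$ attached to the polar part $a$ of the Jacobi form. These Jacobi forms make sense over any ring $R$, and form a module $J^K_{0,1}(R)$. Precise definitions are given in Sections \ref{prelim} and \ref{jacobi}.

\begin{theorem}[Modular converse theorem]\label{converse}
Let $\ell$ be any prime. Let $\Psi$ be a nonzero meromorphic modular form with trivial character, and let $a$ be a polar part such that:
$$\dv\Psi\equiv Z(a)\pmod\ell.$$
Then $a \bmod\ell$ is the polar part of an element of $J^K_{0,1}(\F_\ell)$.
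\end{theorem}

No condition is imposed on the components of $\dv\Psi$ whose multiplicity is divisible by $\ell$. This is what allows the theorem to detect divisibility in the Picard group. Its model in characteristic $0$ is the converse theorem of Bruinier \cite{Bru14}, whose proof is analytic. Our proof uses two older observations. The input of a Borcherds product can be read off from its first two Fourier--Jacobi coefficients \cite{GN}. In characteristic $\ell$, a function whose divisor is a multiple of $\ell$ has a regular logarithmic derivative \cite{Ser}.

\begin{theorem}[Compatibility with reduction]\label{reduction}
The map $J^K_{0,1}(\Z)\to J^K_{0,1}(\F_\ell)$ is surjective when $\ell\geq5$. If $K=E_8^2\oplus\langle2d\rangle$, it is surjective for every $\ell$.
\end{theorem}

The primes $\ell\geq5$ play the role of the banal primes, since they divide the order of no automorphism of an elliptic curve. We treat $2$ and $3$ only for the K3 lattices. For other lattices, such as that of cubic fourfolds, we obtain the following statement about the stack $\cX$ attached to $L$.

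\begin{corollary}\label{general}
The module $\Pic(\cX)\otimes\Z[\frac16]$ is generated by $\lambda$ and the Heegner divisors.
\end{corollary}

\subsection{Contents}

Section \ref{prelim} fixes notation and recalls Borcherds products. Section \ref{jacobi} introduces Jacobi forms over a ring and proves Theorem \ref{reduction}. Section \ref{conv} proves Theorem \ref{converse}. Section \ref{picard} deduces Theorem \ref{main} and Corollary \ref{general}. The rational result of \cite{BLMM} is used only in that last section.

\tableofcontents

\section{Preliminaries}\label{prelim}

\subsection{Notation and conventions}

We write $\ee(t)=e^{2i\pi t}$ and $Q(u)=\frac12(u,u)$. Let $K$ and $L$ be as above. Let $\cD^\bullet$ be one of the two components of:
$$\{w\in L\otimes\C \mid (w,w)=0,\ (w,\bar w)<0\},$$
and let $\cD=\cD^\bullet/\C^\times$. Let $\Gamma$ be the group of isometries of $L$ which preserve $\cD^\bullet$ and act trivially on $L^\vee/L=K^\vee/K$. The quotient $\cX=[\Gamma\backslash\cD]$ is a smooth algebraic stack, with tautological line bundle $\lambda$.

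Since $K$ contains $E_8$, the only characters of $\Gamma$ are $1$ and $\det$ \cite[Th. 1.7]{GHS}. Let $\delta\in\Pic(\cX)$ be the class defined by $\det$. Invertible functions on $\cX$ are constant, so the Kummer sequence shows that the torsion of $\Pic(\cX)$ is $\{0,\delta\}$, as in \cite{DFV}.

A modular form of weight $k$ is a holomorphic $\Gamma$-invariant function on $\cD^\bullet$ which is homogeneous of degree $-k$. These forms make up a finitely generated graded ring $M$. The variety $\operatorname{Spec}M$ is the union of the open set $\Gamma\backslash\cD^\bullet$ and of the cones over the cusps \cite{BB}. A meromorphic modular form is a rational section of some $\lambda^k$, that is, a quotient of two modular forms. Characters are trivial unless otherwise stated.

Write $L^\vee=U\oplus N$, where $N=\Z\oplus K^\vee\oplus\Z$ and $Q(n,r,s)=Q(r)-ns$. This identifies $\cD$ with a tube domain with coordinates $\mathbf z=(\tau,z,\tau')$, where $z\in K\otimes\C$. For $v=(n,r,s)\in N$ we put:
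$$\langle v,\mathbf z\rangle=n\tau+(r,z)+s\tau',\qquad X^v=\ee(\langle v,\mathbf z\rangle)=q^n\zeta^r\xi^s.$$
The Fourier series of a modular form is supported on the $v$ with $n,s\geq0$ and $Q(v)\leq0$. Its coefficient of $\xi^s$ is a Jacobi form of index $sK$, where $sK$ denotes $K$ with the form $sQ$.

\begin{defi}
A \emph{polar part} is an even integer-valued function $a$ on $\{u\in L^\vee\mid Q(u)>0\}$ which depends only on $Q(u)$ and $u\bmod L$, and which vanishes for $Q(u)$ large. Its \emph{Heegner divisor} is $Z(a)=\sum_{u/\pm1}a(u)\,u^\perp$.
\end{defi}

Divisors are always taken on $\cD$. If $u$ is primitive, the multiplicity of $u^\perp$ in $Z(a)$ is $\sum_{j\geq1}a(ju)$. By Eichler's criterion, the $\Gamma$-orbit of a primitive $u$ is determined by $Q(u)$ and $u \bmod L$. M\"obius inversion then shows that the $Z(a)$ are exactly the integral combinations of $\Gamma$-orbits of hyperplanes $u^\perp$.

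\subsection{Borcherds products}

All Jacobi forms are allowed a pole at $q=0$. Those with no negative power of $q$ are called weak. If $\phi=\sum c(n,r)q^n\zeta^r$ has weight $0$ and index $K$, then $c(n,r)$ depends only on $Q(r)-n$ and $\pm r\bmod K$. So $\phi$ has a polar part $a_\phi$, determined by $a_\phi(n,r,1)=c(n,r)$ for $n<Q(r)$.

\begin{theo}[{\cite[Th. 13.3]{Bor}, in the form of \cite[Th. 4.2]{Gri18}}]\label{borcherds}
Suppose that $\phi$ has integer coefficients. There is a meromorphic modular form $B_\phi$ with a character, of weight $c(0,0)/2$ and divisor $Z(a_\phi)$, whose expansion is a monomial times:
$$\prod_{v=(n,r,s)>0}(1-X^v)^{c(ns,r)}.$$
Here $v>0$ means $s>0$, or $s=0<n$, or $s=n=0$ and $r<0$ for a fixed ordering of $K^\vee$. The product of the factors with $s>0$ is $\exp(-\sum_{s\geq1}\phi_s\xi^s)$, where $\phi_s$ is a Jacobi form of weight $0$ and index $sK$.
\end{theo}

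The weight is an integer. Indeed, let $\alpha\in K$ be a root. The series $E_2\,\phi(\tau,0)-6\sum c(n,r)(r,\alpha)^2q^n$ is modular of weight $2$, so its constant term vanishes. Hence $\sum_rc(0,r)$ is even, and so is $c(0,0)$. The character is determined by the reflection in $\alpha$, hence by the parity of the order along $\alpha^\perp$. In $\Pic(\cX)$ we therefore have:
\begin{equation}\label{relation}
[Z(a_\phi)]=\frac{c(0,0)}2\,\lambda+\Big(\sum_{j\geq1}c(-j^2,0)\Big)\delta.
\end{equation}

\begin{lem}\label{auxiliary}
Let $a$ be a polar part. There is an integral $\phi_0$ with nonnegative coefficients such that:
\begin{enumerate}[label=\textup{\alph*)}]
\item $a_{\phi_0}$ is positive on the support of $a$, and $B=B_{\phi_0}$ belongs to $M$;
\item $\Gamma$ acts freely on $\{B\neq0\}\subset\cD^\bullet$, with quotient $\operatorname{Spec}M[1/B]$.
\end{enumerate}
\end{lem}

\begin{proof}
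Embed $K$ primitively in an even unimodular positive definite lattice of some rank $24m$. Let $\Theta$ be the Jacobi theta series of that lattice, restricted to $K\otimes\C$. Every $r\in K^\vee$ occurs in $\Theta$. The form $\phi_0=2j(\tau)^b\,\Theta/\Delta^m$ has nonnegative coefficients, and any given finite set of them is positive for $b$ large. This gives a), and we may also make $B$ vanish on any finite set of hyperplanes $u^\perp$.

Suppose that $\gamma\neq1$ has a fixed point in $\cD^\bullet$. Then $\gamma$ has finite order, and its fixed points lie in $u^\perp$ for any nonzero $u\in(\gamma-1)L$. There are finitely many conjugacy classes of such $\gamma$. There are also finitely many cusps. The cusp of an isotropic subspace $I$ lies in the closure of $u^\perp$ for any $u\in I^\perp$ with $Q(u)>0$. Making $B$ vanish on all these hyperplanes gives b).
\end{proof}

\section{Modular Jacobi forms}\label{jacobi}

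\subsection{The Weil bundle}

In this subsection $K$ is any even positive definite lattice. Let $E$ be the universal elliptic curve over the stack $\mathcal M_{1,1}$ over $\Z$, with Hodge bundle $\omega$. Put $\mathcal N=\cO_E(0)\otimes\omega$. A basis $(\epsilon_i)$ of $K$ gives projections $p_i:E\otimes K\to E$ and a relatively ample line bundle:
$$\cL=\bigotimes_i p_i^*\mathcal N^{2Q(\epsilon_i)}\otimes\bigotimes_{i<j}\big((p_i+p_j)^*\mathcal N\otimes p_i^*\mathcal N^{-1}\otimes p_j^*\mathcal N^{-1}\big)^{(\epsilon_i,\epsilon_j)}.$$

\begin{defi}
For $s\geq0$, the \emph{Weil bundle} $\cW^K_s$ is the direct image of $\cL^s$ on $\mathcal M_{1,1}$. For a ring $R$ we put $J^K_{k,s}(R)=H^0((E\otimes K)_R,\cL^s\otimes\omega^k)$.
\end{defi}

Over $\overline\F_\ell$, with $\ell\nmid\det(sK)$, a fibre of $\cW^K_s$ is the unique irreducible representation of weight one of a Heisenberg group \cite{Mum}. This is the setting of the modular Stone--von Neumann theorem, and the basis in b) below is a Schr\"odinger model. The bundle itself is defined at every prime. We use the following standard facts.

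\begin{prop}\label{weil}\
\begin{enumerate}[label=\textup{\alph*)}]
\item For $s\geq1$, $\cW^K_s$ is a vector bundle of rank $\det(sK)$. Its formation commutes with base change and takes orthogonal sums to tensor products.
\item Over the Tate curve it has as a basis the theta series of the classes of $K^\vee$ modulo $\{sx\mid x\in K\}$. So each $\phi\in J^K_{k,s}(R)$ has a Fourier series $\sum c(n,r)q^n\zeta^r$. The coefficient $c(n,r)$ depends only on $sn-Q(r)$ and the class of $r$, and vanishes for $sn-Q(r)\ll0$. Fourier series respect products.
\item A form is determined by its Fourier series, and is defined over any subring containing its coefficients. Over $\C$ one obtains the classical Jacobi forms of weight $k$ and index $sK$.
\end{enumerate}
\end{prop}

Part a) follows from the vanishing of the higher cohomology of an ample bundle on an abelian variety. Part b) is the theory of theta functions on a degenerating abelian variety \cite[Chap. II--III]{FC}. Part c) is the $q$-expansion principle \cite[1.6]{Kat} for the vector bundle $\cW^K_s\otimes\omega^k$; see also \cite{Kra}. For $s=0$ these are the usual facts on elliptic modular forms.

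\subsection{The Weierstrass model}

Let $\mathsf J_{k,d}(R)=J_{k,1}^{\langle2d\rangle}(R)$, with $k$ even and $R$ equal to $\Z$ or a field. Its elements are the sections of $\cO_E(2d\cdot0)\otimes\omega^{k+2d}$. We use the notation $a_i,b_i,c_4,c_6,\Delta$ of \cite{Del} for Weierstrass equations. A \emph{covariant} of weight $\kappa$ is a polynomial in $R[a_1,\dots,a_6,\Delta^{-1}][x]$ which defines a section of $\omega^\kappa$ on $E\setminus0$.

A section of even weight is invariant under $[-1]$, so it is a polynomial in $x$. Thus $\mathsf J_{k,d}(R)$ is the module of covariants $P$ of weight $k+2d$ and degree at most $d$. The Fourier series of $P$ is $\phi_{-2,1}^d\,P(x)$, evaluated on the Tate curve. With $Y=\zeta-2+\zeta^{-1}$, we have:
$$\phi_{-2,1}=Y+O(q),\qquad x=Y^{-1}+O(q).$$

Translating the $b_i$ by $x$ gives covariants $\beta_i$ of weight $i$:
\begin{align*}
\beta_2&=12x+b_2, & \beta_6&=4x^3+b_2x^2+2b_4x+b_6,\\
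\beta_4&=6x^2+b_2x+b_4, & \beta_8&=3x^4+b_2x^3+3b_4x^2+3b_6x+b_8.
\end{align*}
They satisfy $4\beta_8=\beta_2\beta_6-\beta_4^2$. Their derivatives in $x$ are $\beta_2'=12$, $\beta_4'=\beta_2$, $\beta_6'=2\beta_4$ and $\beta_8'=3\beta_6$. We define:
\begin{align*}
e_0&=\beta_2^2-24\beta_4=c_4, & f_0&=-\beta_2^3+36\beta_2\beta_4-216\beta_6=c_6,\\
e_1&=\beta_2\beta_4-18\beta_6, & f_1&=-\beta_2^2\beta_4+30\beta_4^2-72\beta_8,\\
e_2&=4\beta_4^2-3\beta_2\beta_6, & f_2&=-\beta_2^2\beta_6+36\beta_4\beta_6-8\beta_2\beta_8,\\
e_3&=3\beta_4\beta_6-2\beta_2\beta_8, & f_3&=27\beta_6^2-\beta_2^2\beta_8.
\end{align*}
Then $e_i'=ie_{i-1}$ and $f_i'=if_{i-1}$. So $e_i$ and $f_i$ have degree $i$, with leading coefficients $c_4$ and $c_6$. These are Weierstrass versions of the integral Jacobi forms studied by Gritsenko \cite{Gri99}.

\begin{lem}\label{leading}
Let $n\geq1$ and let $p\in\Z[Y]$ have degree at most $d$. Some element of $\mathsf J_{-8,d}(\Z)$ has Fourier series $p(Y)q^{-n}+O(q^{1-n})$.
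\end{lem}

\begin{proof}
Let $0\leq m\leq d$, and write $m=i+4j=i'+3j'$ with $0\leq i,i'\leq3$. The covariants $e_i\beta_8^j$ and $e_{i'}\beta_6^{j'}$ have degree $m$ and weight $4+2m$. Their leading coefficients are $3^jc_4$ and $4^{j'}c_4$, so an integral combination has leading coefficient $c_4$. The same argument applies to $c_6$.

Now $12n-8+2(d-m)$ is even and at least $4$. Multiplying by a monomial in $c_4$ and $c_6$, we obtain a covariant $P_m\in\Z[a_1,\dots,a_6][x]$ of degree $m$ and weight $12n-8+2d$, whose leading coefficient is $\pm1+O(q)$ on the Tate curve. The coefficient of $q^{-n}$ in the Fourier series of $\Delta^{-n}P_m$ is a polynomial in $Y$ of degree at most $d$, with lowest term $\pm Y^{d-m}$. These $d+1$ polynomials form a basis.
\end{proof}

\subsection{Compatibility with reduction}

\begin{proof}[Proof of Theorem \ref{reduction}]
Over $\Z[\frac16]$, the stack $\mathcal M_{1,1}$ is the quotient of an affine scheme by $\mathbb G_m$. Taking global sections is therefore exact. With Proposition \ref{weil} a), this settles the case $\ell\geq5$.

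Let now $K=E_8^2\oplus\langle2d\rangle$ and $\ell\in\{2,3\}$. The theta series of $E_8$ is a section of the line bundle $\cW_1^{E_8}\otimes\omega^4$. It vanishes nowhere over $\C$, and is nonzero modulo every prime. Its divisor is thus empty. By Proposition \ref{weil} a), multiplication by the theta series of $E_8^2$ is an isomorphism:
\begin{equation}\label{e8}
\mathsf J_{-8,d}(R)\simeq J^K_{0,1}(R).
\end{equation}
We must lift the elements of $\mathsf J_{-8,d}(\F_\ell)$. Define an integer $g$ and covariants $h,V,W$ over $\F_\ell$ by:
$$\begin{array}{c|cccc}
 & g & h & V & W\\ \hline
\ell=2 & 4 & a_1 & a_1x+a_3 & \beta_8\\
\ell=3 & 3 & b_2 & b_2x+b_4 & \beta_6
\end{array}$$
The weights of $h,V,W$ are $\ell-1$, $\ell+1$ and $2g$, and $W$ is monic of degree $g$. The covariants of degree $0$ form the ring $\F_\ell[h,\Delta^{\pm1}]$ \cite{Del}.

\begin{lem}
A covariant over $\F_\ell$ of degree at most $d$ is a linear combination of monomials $\Delta^bh^uV^iW^j$ with $u,j\geq0$, $0\leq i<g$ and $i+gj\leq d$.
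\end{lem}

\begin{proof}
The polynomial $V^iW^j$ has degree $i+gj$ and leading coefficient $h^i$. So the covariant is $\sum c_{ij}V^iW^j$, with homogeneous $c_{ij}\in\F_\ell[h^{\pm1},\Delta^{\pm1}]$. Suppose that some $c_{ij}$ has a pole along $h=0$. Multiply by the least power of $h$ which removes all these poles, and restrict to the supersingular curve. There $V$ is a nonzero constant. We obtain $\sum_i\bar c_{ij}V^i=0$ for every $j$, where the $\bar c_{ij}$ are not all zero.

A homogeneous element of $\F_\ell[h,\Delta^{\pm1}]$ which is nonzero on the supersingular curve has weight divisible by $12$. The weights $i(\ell+1)$, for $0\leq i<g$, are distinct modulo $12$. So for each $j$ at most one $\bar c_{ij}$ is nonzero, which is a contradiction.
\end{proof}

Consider such a monomial of weight $2d-8$. Put $t=(u+i)(\ell-1)$ and $\sigma=d-i-gj\geq0$. Comparing weights gives:
$$t\equiv4+2\sigma\pmod{12}.$$
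In particular $t$ is even. The factor $\Delta^bW^j$ lifts with the same degree. So it is enough to lift $h^uV^i$ to a covariant of degree at most $i+\sigma$. Observe that $\sigma\geq1$ if $t\in\{2,6\}$.
\begin{itemize}
\item If $t=0$ there is nothing to prove.
\item If $t=2$, then $h^uV^i$ is the reduction of $\beta_{2i+2}$, which has degree $i+1$.
\item If $t\geq4$, then $h^uV^i$ is the reduction of $e_i$ times a power of $h$ of weight $t-4$. Indeed $e_i$ reduces to $h^{4-i}V^i$ if $\ell=2$, and to $h^{2-i}V^i$ if $\ell=3$ and $i\leq2$. When $t\neq6$, this power of $h$ lifts up to sign to a monomial in $c_4,c_6$, of degree $0$. When $t=6$ it lifts to $\beta_2$, of degree $1$.
\end{itemize}
The degree is at most $i+\sigma$ in each case.
\end{proof}

\section{The modular converse theorem}\label{conv}

\subsection{Denominators}

We first show that modular forms can be reduced modulo $\ell$. This is known from integral models of Shimura varieties \cite{Mad}. We give a direct proof, which follows the method of Siegel and Baily \cite{Bai}. We shall often use that a power series ring over a regular factorial ring is factorial \cite{Sam}.

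\begin{prop}\label{bounded}
The Fourier coefficients of a modular form $F$ lie in a finitely generated subfield of $\C$. This field can be chosen so that they are bounded under every embedding of it into a finite extension of $\Q_\ell$.
\end{prop}

\begin{proof}
Let $S\subset M$ be the $\C$-span of the forms with integer coefficients. The statement is clear for $F\in S$. For $m\geq0$, $\mu\in L^\vee/L$ and $k$ large, consider the modular form:
$$P_{m,\mu,k}(w)=\sum_{u\in\mu,\ u\neq0,\ Q(u)=-m}(u,w)^{-k}.$$
By unfolding, it is a multiple of the additive theta lift of a Poincar\'e series, or of an Eisenstein series if $m=0$; see \cite{Oda}. The additive lift of a holomorphic Jacobi form has coefficient $\sum_{t\mid v}t^{k-1}c(ns/t^2,r/t)$ at $v\neq0$, and its constant term is a rational multiple of $c(0,0)$ \cite[Th. 14.3]{Bor}. Holomorphic Jacobi forms are spanned by integral ones, by Proposition \ref{weil} and flat base change. Hence $P_{m,\mu,k}\in S$.

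Recall that the absolutely convergent power sums of a family of nonzero complex numbers, taken for all large exponents, determine the family. So the $P_{0,0,k}$ have no common zero on $\cD^\bullet$. On the cusp of an isotropic plane $I$, they restrict to the classical Eisenstein series of the lattice $I\cap L$. These have no common zero either, even at infinity. Therefore $M$ is finite over $S$.

Let $w\in\cD^\bullet$ be very general, so that $u\mapsto(u,w)$ is injective on $L^\vee$. Suppose that every element of $S$ takes the same value at $w$ and at $w'\in\cD^\bullet$. For each $(m,\mu)$, the families $(u,w)$ and $(u,w')$ then coincide. The vectors with $Q(u)<0$ generate $L^\vee$, so there is an automorphism $\gamma$ of the group $L^\vee$ with $(\gamma u,w')=(u,w)$. It preserves the norm and the class of every vector with $Q(u)<0$, hence of every vector. So $\gamma w=w'$ and $\gamma\in\Gamma$. Thus $\operatorname{Spec}M\to\operatorname{Spec}S$ is birational.

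Consequently $F$ is a quotient of two forms in $S$, and satisfies a monic equation over $S$. Take the field generated by the coefficients of the finitely many elements of $S$ involved. It contains the coefficients of $F$. Embed it in a finite extension of $\Q_\ell$, with ring of integers $\cO$. Since $\cO[K^\vee][[q,\xi]][1/\ell]$ is integrally closed, it contains $F$.
\end{proof}

\subsection{Valuations away from a Borcherds product}

Let $\Psi=F/G$ and $a$ be as in Theorem \ref{converse}, with $F,G$ modular forms. Choose $B$ as in Lemma \ref{auxiliary}. The variety $\operatorname{Spec}M[1/B]$ is smooth, and the divisor of $\Psi$ on it is a multiple of $\ell$. So $(\Psi)=\mathfrak a^{-\ell}$ for a graded invertible fractional ideal $\mathfrak a$. Let $g_i$ be homogeneous generators of $\mathfrak a$. The $g_i^\ell$ generate $\mathfrak a^\ell$, so there are homogeneous $h_i\in M[1/B]$ such that:
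\begin{equation}\label{bezout}
\Psi g_i^\ell\in M[1/B]\quad\text{and}\quad\sum_ih_i\,\Psi g_i^\ell=1.
\end{equation}

These relations involve finitely many modular forms. Apply Proposition \ref{bounded} to all of them, and adjoin the finitely many roots of unity needed in Section \ref{polar}. Embed the resulting field in a finite extension of $\Q_\ell$. Let $\cO$ be its ring of integers, $\varpi$ a uniformizer and $\F$ the residue field. We scale $F$ and $G$ so that their coefficients lie in $\cO$ and their reductions $\bar F$, $\bar G$ are nonzero.

\begin{lem}\label{valuation}
Let $A$ be a factorial $\cO$-algebra. Suppose that the above forms are sent to nonzero elements of $A[1/\varpi]$, in a way which preserves \eqref{bezout}. Then the valuation of $\Psi$ at any prime element not dividing $\varpi B$ is a multiple of $\ell$.
\end{lem}

\begin{proof}
At such a prime all the $h_i$ and $\Psi g_i^\ell$ are integral. By \eqref{bezout}, one of the $\Psi g_i^\ell$ is a unit.
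\end{proof}

\subsection{Construction of the Jacobi form}

By Proposition \ref{weil} c), the Fourier--Jacobi coefficients of $F$ and $G$ are Jacobi forms over $\cO$. Write $\bar F=F_b\xi^b+F_{b+1}\xi^{b+1}+\cdots$ and $\bar G=G_c\xi^c+G_{c+1}\xi^{c+1}+\cdots$, with $F_b$ and $G_c$ nonzero. We define:
\begin{equation}\label{phibar}
\bar\phi=\frac{G_{c+1}}{G_c}-\frac{F_{b+1}}{F_b}.
\end{equation}
This is a rational section of $\cL$ on $(E\otimes K)_\F$. If $\partial=\xi\,\partial/\partial\xi$ and $\bar\Psi=\bar F/\bar G$, then $-\bar\phi$ is the coefficient of $\xi$ in $\partial\bar\Psi/\bar\Psi$.

\begin{prop}\label{regular}
The section $\bar\phi$ is regular, that is, $\bar\phi\in J^K_{0,1}(\F)$.
\end{prop}

\begin{proof}
Pull $E\otimes K$ back to the scheme of Weierstrass equations over $\cO$. The result is smooth over $\cO$ with integral special fibre. Let $C$ be its local ring at any point of that fibre, and trivialize $\cL$ and $\omega$ over $C$. The ring $A=C[[\xi]]$ is regular and local, hence factorial. Fourier--Jacobi expansion sends our forms to $A[1/\varpi]$, and $\varpi$ divides neither $F$ nor $G$.

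Consider the product of the factors of $B$ with $s>0$. Its coefficients in $\xi$ are Jacobi forms, by the exponential formula of Theorem \ref{borcherds}. They have integer Fourier coefficients, by the product formula. They are therefore defined over $\Z$, and this product is a unit of $A$. So $B$ is a unit times a power of $\xi$ times an element of $C$.

Prime elements of $C$ remain prime in $A$. Lemma \ref{valuation} now gives:
$$\Psi=u\,\xi^m\,\eta\,\psi^\ell,$$
where $u\in A^\times$, $m\in\Z$, $\eta\in\operatorname{Frac}C$ and $\psi\in\operatorname{Frac}A$, with $\eta$ and $\psi$ prime to $\varpi$. Modulo $\varpi$, the derivation $\partial$ kills $\bar\eta$ and $\bar\psi^\ell$. Hence:
$$\partial\bar\Psi/\bar\Psi=m+\partial\bar u/\bar u\in(C/\varpi)[[\xi]].$$
So $\bar\phi$ is regular at the chosen point.
\end{proof}

\subsection{Computation of the polar part}\label{polar}

\begin{prop}\label{polarpart}
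For $n<Q(r_0)$, the coefficient of $q^n\zeta^{r_0}$ in $\bar\phi$ is $a(n,r_0,1)\bmod\ell$.
\end{prop}

\begin{proof}
By Proposition \ref{weil} b), we may take $r_0$ in a fixed set of representatives of $K^\vee/K$. We change coordinates so that the monomial in question has a negative exponent. For $v=(n,r,s)$ put $\deg v=n-(r,r_0)+sQ(r_0)$. Then:
\begin{equation}\label{degree}
s\deg v=Q(r-sr_0)-Q(v).
\end{equation}
In particular $\deg(n,r_0,1)=n-Q(r_0)<0$. Choose $t\geq1$ with $tQ(K^\vee)\subset\Z$, and put:
$$T=\ee(\tau/t),\qquad\zeta_0^r=\ee((r,z+r_0\tau)),\qquad\xi_0=\ee(\tau'-Q(r_0)\tau).$$
Then $X^v=T^{t\deg v}\zeta_0^r\xi_0^s$. By \eqref{degree}, our modular forms lie in $A[1/\varpi]$, where $A$ is now the factorial ring $\cO[K^\vee][[T,\xi_0]]$. For the same reason, the Fourier series of a Jacobi form over $\F$ becomes an element of $\F[K^\vee]((T))$. This rewriting respects products, so \eqref{phibar} remains valid.

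\emph{The prime factors of $B$.} The vectors $v$ occurring in the product for $B$ have $Q(v)$ bounded above. By \eqref{degree}, only finitely many of them have a given $s$ and bounded degree. Also, only finitely many satisfy $s>0>\deg v$, since then $s/t\leq Q(v)$. So the product converges in the new variables too, and has the same Fourier series.

A factor $1-X^v$ is a unit of $A$ up to a monomial, except in two cases. If $s=\deg v=0$, it lies in $\cO[K^\vee]$. If $s>0>\deg v$, it is, up to a power of $T$, a product of binomials:
\begin{equation}\label{binomial}
p=T^\alpha-\varepsilon\,\zeta_0^\rho\,\xi_0^\sigma.
\end{equation}
Here $\alpha,\sigma>0$, the vector $(\alpha,\rho,\sigma)$ is primitive and $\varepsilon$ is a root of unity. These are the roots of unity that we included in $\cO$.

\begin{lem}\label{order}
The binomial $p$ is prime in $A$. The valuation at $p$ of $F$, of $G$, or of a Laurent polynomial in the $X^v$ equals its order along any hyperplane of $\cD$ on which $p$ vanishes.
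\end{lem}

\begin{proof}
Give $T$, $\zeta_0^r$ and $\xi_0$ the weights $\sigma$, $0$ and $\alpha$. Then $p$ is homogeneous. It is irreducible as a polynomial, over $\cO$ and over $\C$, because its exponent vector is primitive. So the graded ring of $A/p$ is a domain, and $p$ is prime.

Write $F=\sum F_{(m)}$ as the sum of its homogeneous components, which are polynomials. The valuation of $F$ at $p$ is the minimum of those of the $F_{(m)}$. The valuation of $F_{(m)}$ is its order along the hyperplane. The grading comes from a group of real translations $\mathbf z\mapsto\mathbf z+y\mathbf z_0$, $y\in\mathbb R$, which preserves $\cD$ and the hyperplane. We have:
$$F_{(m)}(\mathbf z)=\int_0^1F(\mathbf z+y\mathbf z_0)\,\ee(-my)\,dy,$$
and $\sum F_{(m)}$ converges locally uniformly. So the order of $F$ is also the minimum of the orders of the $F_{(m)}$. The other cases are identical.
\end{proof}

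\emph{Removing the binomials.} Consider the finite product:
$$\Pi=\prod_{v\in N,\ s>0>\deg v}(1-X^v)^{a(v)}.$$
Its factors are among those of $B$, by Lemma \ref{auxiliary} a). A hyperplane on which a binomial \eqref{binomial} vanishes has an equation $\langle v_0,\mathbf z\rangle=i/m$. Here $v_0\in N$ is primitive with $s>0>\deg v_0$, and $i/m$ is in lowest terms. This hyperplane is $u^\perp$ for a primitive $u\in L^\vee$ with the same norm and class as $mv_0$. Its multiplicity in $Z(a)$ is thus $\sum_{j\geq1}a(jmv_0)$, which is also its multiplicity in $\dv\Pi$. By hypothesis, the order of $\Psi/\Pi$ along it is a multiple of $\ell$.

By Lemmas \ref{valuation} and \ref{order}, we can therefore write:
$$\Psi/\Pi=u\,\xi_0^m\,\eta\,\psi^\ell.$$
Here $u\in A^\times$, the element $\eta$ does not involve $\xi_0$, and $\eta,\psi$ are prime to $\varpi$. Modulo $\varpi$, with $\partial=\xi_0\,\partial/\partial\xi_0$, we obtain:
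$$\partial\bar\Psi/\bar\Psi-\partial\bar\Pi/\bar\Pi\in\F[K^\vee][[T,\xi_0]].$$
Take the terms of degree one in $\xi_0$. This gives:
$$\bar\phi\,\xi-\sum_{v=(n,r,1),\ \deg v<0}a(v)X^v\in\xi_0\,\F[K^\vee][[T]].$$
The right side contains no negative power of $T$. Since $\deg(n,r_0,1)<0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
By Propositions \ref{regular} and \ref{polarpart}, the form $\bar\phi\in J^K_{0,1}(\F_\ell)\otimes\F$ has polar part $a\bmod\ell$. Apply an $\F_\ell$-linear map $\F\to\F_\ell$ which sends $1$ to $1$.
\end{proof}

\section{Picard groups}\label{picard}

\subsection{Saturation}

Let $\mathsf P=\Pic(\cX)/\langle\delta\rangle$, which is torsion free. Let $\mathsf H$ be the group of pairs $(k,a)$, where $k\in\Z$ and $a$ is a polar part, modulo the pairs $(-c(0,0)/2,\,a_\phi)$ for $\phi\in J^K_{0,1}(\Z)$. By \eqref{relation}, there is a homomorphism:
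$$\mathsf H\to\mathsf P,\qquad(k,a)\mapsto k\lambda+[Z(a)].$$
Its cokernel is a torsion group. This is the theorem of \cite{BLMM} that Heegner divisors span $\Pic(\cX)\otimes\Q$.

\begin{lem}\label{primitive}
If $k\lambda\in\ell\mathsf P$, then $\ell$ divides $k$.
\end{lem}

\begin{proof}
A root of $K$ gives an embedding $U\oplus U\oplus A_1\subset L$. It defines a morphism to $\cX$ from the stack $\mathcal A_2$ of principally polarized abelian surfaces, and $\lambda$ pulls back to the Hodge class. In $\mathcal A_2$, the complement of the irreducible divisor $D$ of products is the stack of smooth curves of genus $2$. Its Picard group is generated by $\lambda$ \cite{Vis}. Igusa's form $\chi_{10}$ gives $2[D]=10\lambda$. So $\Pic(\mathcal A_2)$ modulo torsion is infinite cyclic, generated by $\lambda$, and the lemma follows by pullback.
\end{proof}

\begin{prop}\label{saturation}
The map $\mathsf H/\ell\mathsf H\to\mathsf P/\ell\mathsf P$ is injective when $\ell\geq5$. If $K=E_8^2\oplus\langle2d\rangle$, it is injective for every $\ell$.
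\end{prop}

\begin{proof}
Suppose that $k\lambda+[Z(a)]=\ell y+j\delta$ in $\Pic(\cX)$. We may assume $j=0$. If $\ell$ is odd, this is because $\delta=\ell\delta$. If $\ell=2$, Lemma \ref{leading} and \eqref{e8} give a form coming from $q^{-1}+O(1)$. Its relation \eqref{relation} involves $\delta$, so we can change $j$ without changing the class of $(k,a)$ in $\mathsf H$.

The generic stabilizer of $\cX$ is contained in $\{\pm1\}$, and $-1$ acts nontrivially on $\lambda$. So $y$ or $y+\lambda$ has a nonzero rational section, with divisor $D$ say. Then $Z(a)-\ell D$ is the divisor of a meromorphic modular form with trivial character. By Theorems \ref{converse} and \ref{reduction}, we have $a=a_\phi+\ell a'$ for some $\phi\in J^K_{0,1}(\Z)$ and some polar part $a'$. In $\mathsf H$ this gives:
$$(k,a)=(k',\ell a'),\qquad k'=k+c(0,0)/2.$$
Then $k'\lambda\in\ell\mathsf P$. By Lemma \ref{primitive}, $\ell$ divides $k'$, so $(k,a)\in\ell\mathsf H$.
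\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
Since $\mathsf P$ is torsion free, Proposition \ref{saturation} shows that the cokernel of $\mathsf H\to\mathsf P$ has no element of order $\ell$ for $\ell\geq5$. It is a torsion group, so it vanishes after inverting $6$.
\end{proof}

\subsection{The case of K3 surfaces}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K=E_8^2\oplus\langle2d\rangle$. By \cite{DFV}, the period map induces an isomorphism $\Pic(\cX)\simeq\Pic(\mathcal K_{2d})$, and this group is finitely generated. Sending $\beta$ to its projection on $H^\perp$ identifies $Z(n,r)$ with the Heegner divisor of the characteristic function of:
$$\{u\in L^\vee\mid Q(u)=r^2/4d-n,\ u\equiv\pm r\text{ in }L^\vee/L=\Z/2d\Z\}.$$
These functions, for $0\leq r\leq d$ and $4dn<r^2$, form a basis of the polar parts. Under \eqref{e8}, the coordinates of $a_\phi$ are the coefficients $c(n,r)$ of the corresponding element of $\mathsf J_{-8,d}(\Z)$.

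The Laurent polynomials $1$ and $\zeta^r+\zeta^{-r}$, $1\leq r\leq d$, form a basis of the polynomials of degree at most $d$ in $Y$. So Lemma \ref{leading} allows us to eliminate from $\mathsf H$ all the generators with $n<0$, starting with the smallest $n$. Moreover, a form with $c(n,r)=0$ for $n<0$ and $|r|\leq d$ is weak, by Proposition \ref{weil} b). Therefore $\mathsf H$ has the generators and relations listed in b). In particular it is finitely generated.

By Proposition \ref{saturation}, the map $\mathsf H\to\mathsf P$ is injective modulo every prime. If $\mathsf H$ had $\ell$-torsion, some torsion element would lie outside $\ell\mathsf H$ and would map to zero. So $\mathsf H$ is free, and the map is injective with torsion-free cokernel. The cokernel is also torsion. Hence $\mathsf H\simeq\mathsf P$.

For a weak form, the coefficient of $\delta$ in \eqref{relation} is zero. So the relations in b) hold in $\Pic(\cX)$ itself, and the subgroup considered there maps isomorphically onto $\mathsf P$. This proves b). For a form $q^{-1}+O(1)$ given by Lemma \ref{leading}, the relation \eqref{relation} expresses $\delta$ in terms of $Z(-1,0)$ and the generators of b). This proves a).

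Finally $\mathcal M_{2d}$ is smooth. Its open substack of smooth surfaces is isomorphic to an open substack of $\cX$, and the complement is a union of nodal divisors \cite{DFV}. By a), the Picard group of this open substack is generated by $\lambda$ and Noether--Lefschetz divisors. The excision sequence then gives c).
\end{proof}

\end{document}
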